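\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint,a4wide}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\title[$n$-harmonic maps into a fixed sphere]{Existence of $n$-harmonic maps from closed manifolds into a fixed sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{abstract}
For $n\ge3$ we show that every closed Riemannian $n$-manifold admits a nonconstant $n$-harmonic map into the round sphere $\Sp^N$, provided that $N\ge10(n+3)^2$. If the first conformal eigenvalue of the manifold exceeds a dimensional constant, then $N=n+1$ suffices.

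The maps come from a min-max problem whose level is larger than the energy of the standard bubble, so that no energy threshold prevents concentration. We control concentration by the Morse index. The main step is a lower bound for the index of every $n$-harmonic sphere that has more energy than the equator. This bound requires neither a classification of such spheres nor a gap between their energies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Since the work of Sacks and Uhlenbeck \cite{SaU}, min-max methods have been a main source of critical points of conformally invariant energies. For a closed connected Riemannian manifold $(M,g)$ of dimension $n$ the basic example of such an energy is
\[
 E(u):=\int_M|\nabla u|^n .
\]
In this paper $n\ge3$, and $u$ takes values in the unit sphere $\Sp^N\subset\R^{N+1}$. The Euler--Lagrange system is then $-\operatorname{div}(|\nabla u|^{n-2}\nabla u)=|\nabla u|^nu$.

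\begin{definition}
A map $u\in C^1(M,\Sp^N)$ is \emph{$n$-harmonic} if
\begin{equation}\label{eq:weak}
 \int_M|\nabla u|^{n-2}\langle\nabla u,\nabla v\rangle=\int_M|\nabla u|^n\,u\cdot v
\end{equation}
for all Lipschitz maps $v\colon M\to\R^{N+1}$. Its \emph{index} $\ind(u)$ is the supremum of the dimensions of spaces of Lipschitz fields $w$, with $w\cdot u=0$, on which the form
\[
 Q_u(w):=\int_M|\nabla u|^{n-2}\big(|\nabla w|^2-|\nabla u|^2|w|^2\big)+(n-2)|\nabla u|^{n-4}\langle\nabla u,\nabla w\rangle^2
\]
is negative definite.
\end{definition}
The form $nQ_u$ is the second variation of $E$. Like $E$, it depends only on the conformal class $[g]$. A conformal diffeomorphism of $\Sp^n$ onto a totally geodesic $n$-sphere in $\Sp^N$ is $n$-harmonic, with energy
\[
 E_0:=n^{n/2}|\Sp^n|.
\]

We consider the following existence problem: \emph{is there one sphere which receives a nonconstant $n$-harmonic map from every closed Riemannian $n$-manifold?} For $N>n$ all maps $M\to\Sp^N$ are null-homotopic, and minimization in homotopy classes gives only constants. A min-max sequence, on the other hand, may converge weakly to a constant and leave all of its energy in bubbles. Then it produces a map defined on $\Sp^n$, and none defined on $M$.

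Maps defined on $\Sp^n$ have been constructed in great generality. Martino, Mazowiecka and Schikorra \cite{MMS} obtain one for every closed target with a nontrivial homotopy group in some dimension at least $n$; see also \cite{DML} and the references there. On a prescribed domain, Di Matteo and Lamm \cite[Theorem 1.1]{DML} realize min-max levels that lie below the least energy of a bubble. This applies, for instance, to certain collapsed products.

A second source of $n$-harmonic maps is the conformal eigenvalue
\[
 \Lambda_1(M,[g]):=\sup_{g'\in[g]}\lambda_1(g')\vol(M,g')^{2/n},
\]
where $\lambda_1$ is the first nonzero eigenvalue of the Laplacian. Extremal metrics correspond to $n$-harmonic maps into spheres by Karpukhin and M\'etras \cite{KM}, and maximizers were constructed by Petrides \cite{P2} and Vinokurov \cite{V}. The components of these maps are eigenfunctions, so the dimension of the target is a multiplicity, and the constructions do not bound it in terms of $n$. Karpukhin and Stern developed a min-max theory with a fixed target sphere for surfaces \cite{KS1}, and for the Dirichlet energy in higher dimensions \cite{KS2}. To our knowledge, the problem for the $n$-energy has remained open. Our main result answers it.

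\begin{theorem}[existence]\label{th:main}
Let $n\ge3$ and $N\ge10(n+3)^2$. Every closed connected Riemannian $n$-manifold $(M,g)$ admits a nonconstant $n$-harmonic map $u\in C^{1,\alpha}(M,\Sp^N)$, for some $\alpha>0$. If $(M,g)$ is not conformally diffeomorphic to $\Sp^n$, then $u$ can be chosen with
\[
 E(u)>E_0\qquad\text{and}\qquad\ind(u)\le N+1 .
\]
\end{theorem}
Composition with a totally geodesic isometric immersion preserves $n$-harmonicity. This gives further targets.
\begin{corollary}
For $n$ and $N$ as in Theorem~\ref{th:main}, every closed Riemannian $n$-manifold admits nonconstant $n$-harmonic maps into $\mathbb{RP}^N$, $\mathbb{CP}^N$ and $\mathbb{HP}^N$.
\end{corollary}

For conformal classes with a large conformal eigenvalue we obtain every dimension $N>n$.
\begin{theorem}[codimension one]\label{th:low}
For each $n\ge3$ there is a constant $\Lambda(n)$ with the following property. Every closed connected Riemannian $n$-manifold with $\Lambda_1(M,[g])>\Lambda(n)$ admits a nonconstant $n$-harmonic map $u\in C^{1,\alpha}(M,\Sp^{n+1})$, for some $\alpha>0$.
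\end{theorem}
By a theorem of Colbois and Dodziuk \cite{CD}, every closed manifold of dimension $n\ge3$ carries such conformal classes.

\begin{remark}
We have not optimized the number $10(n+3)^2$. We do not know whether the conclusion of Theorem~\ref{th:low} holds for all conformal classes.
\end{remark}

We now describe the proof of Theorem~\ref{th:main}. As in \cite{KS1}, we use $(N+1)$-parameter families modelled on the M\"obius families of Hersch \cite{H} and Li--Yau \cite{LY}. The min-max level is bounded from below by a first eigenvalue, and a rigidity theorem of Petrides \cite{P1} then places it strictly above $E_0$. We approximate $E$ by the functionals of \cite{DML} and obtain critical points of index at most $N+1$. In the limit, each nonconstant component of the bubble tree has index at least $N-n$, so there is only one such component. It remains to exclude that this component is a bubble.

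For $n=2$ one can use that harmonic spheres are branched minimal immersions with quantized area. No comparable description is available for $n\ge3$. The next theorem replaces it.

\begin{theorem}[index of $n$-harmonic spheres]\label{th:index}
Let $n\ge3$ and let $u\in C^1(\Sp^n,\Sp^N)$ be $n$-harmonic with $E(u)>E_0$. Then
\[
 \ind(u)\ge2N+2-10(n+3)^2 .
\]
\end{theorem}
The point is that the bound does not deteriorate as $E(u)\downarrow E_0$. Hersch's argument gives a second negative direction for a scalar quadratic form associated with $u$, but its margin may be arbitrarily small. Turning this direction into vector fields along $u$ creates error terms. We show that, outside a subspace of $\R^{N+1}$ of dimension at most $n+2$, these errors are bounded by the same margin.

Section~\ref{s:index} contains the index estimates, including Theorem~\ref{th:index}. The approximate critical points are constructed in Section~\ref{s:minmax}, and their limits are studied in Section~\ref{s:bubble}. Theorems~\ref{th:main} and~\ref{th:low} are proved in Sections~\ref{s:main} and~\ref{s:low}. The appendix gives the upper bound for the index of min-max critical points.

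\textbf{Notation.} We write $B(z,s)$ for the open ball with center $z$ and radius $s$, $|B^n|$ for the volume of the unit ball of $\R^n$, and $\fint$ for a mean value. Integrands that contain $|\nabla u|^{n-4}$ are set equal to zero where $\nabla u=0$.

\section{The index estimates}\label{s:index}
Besides Theorem~\ref{th:index} we need two simpler estimates.

\begin{proposition}\label{pr:basic}
Let $u\in C^1(M,\Sp^N)$ be a nonconstant $n$-harmonic map.
\begin{enumerate}
\item[(i)] We have $\ind(u)\ge N-n$.
\item[(ii)] If $M=\Sp^n$, $N=n+1$ and $\ind(u)\le n+2$, then $E(u)\le C_1$, where $C_1$ depends only on $n$.
\end{enumerate}
\end{proposition}

All test fields in this section are tangential projections of functions times constant vectors. Such fields are classical for harmonic maps, see \cite{ScU,ES}. They were used in \cite{KS2} to compare the index with that of a scalar operator.

Write $h:=|\nabla u|$, and $u_e:=u\cdot e$ for $e\in\R^{N+1}$. For Lipschitz functions, scalar or vector valued, let
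\[
 q(v,v'):=\int_M h^{n-2}\langle\nabla v,\nabla v'\rangle-h^n\,v\cdot v',\qquad q(v):=q(v,v).
\]
Equation \eqref{eq:weak} says that $q(u,\cdot)=0$. In particular
\begin{equation}\label{eq:ue}
 \int_M h^nu=0,\qquad\int_M h^{n-2}|\nabla u_e|^2=\int_M h^nu_e^2 .
\end{equation}
For $v\colon M\to\R^{N+1}$ put $v^\top:=v-(u\cdot v)u$ and
\[
 R(v):=\int_M4h^{n-2}|v\cdot\nabla u|^2+(n-2)h^{n-4}\big(\langle\nabla u,\nabla v\rangle-h^2\,u\cdot v\big)^2 .
\]
Here $v\cdot\nabla u=\sum_kv^k\nabla u^k$. The quadratic form $R$ is nonnegative.

\begin{lemma}\label{la:formula}
For every Lipschitz map $v\colon M\to\R^{N+1}$,
\[
 Q_u(v^\top)=q(v)+R(v)-\int_Mh^{n-2}\,|u\cdot\nabla v-v\cdot\nabla u|^2 .
\]
\end{lemma}
\begin{proof}
Let $\psi:=u\cdot v$, $X:=u\cdot\nabla v$ and $Y:=v\cdot\nabla u$, so that $\nabla\psi=X+Y$. Since $q(u,\psi v)=0$,
\[
 q(\psi u,v)=q(\psi u,v)-q(u,\psi v)=\int_Mh^{n-2}\langle\nabla\psi,X-Y\rangle .
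\]
Since $|u|=1$, we also have $q(\psi u)=\int_Mh^{n-2}|\nabla\psi|^2$. Therefore
\[
\begin{split}
 q(v^\top)&=q(v)+\int_Mh^{n-2}\big(|X+Y|^2-2\langle X+Y,X-Y\rangle\big)\\
 &=q(v)+\int_Mh^{n-2}\big(4|Y|^2-|X-Y|^2\big).
\end{split}
\]
Finally, $\langle\nabla u,\nabla v^\top\rangle=\langle\nabla u,\nabla v\rangle-h^2\psi$.
\end{proof}

For a constant vector $e$, the lemma and \eqref{eq:ue} give
\begin{equation}\label{eq:const}
 R(e)=(n+2)\int_Mh^nu_e^2,\qquad Q_u(e^\top)=(n+1)\int_Mh^nu_e^2-E(u)|e|^2 .
\end{equation}
The form $e\mapsto\int_Mh^nu_e^2$ has trace $E(u)$. We will repeatedly use the following consequence of diagonalization.
\begin{equation}\label{eq:trace}
\parbox{0.82\textwidth}{If $A$ is a nonnegative quadratic form on a Euclidean space and $\mu>0$, then $A(e)<\mu|e|^2$ for all $e\ne0$ in a subspace of codimension at most $\mu^{-1}\operatorname{tr}A$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{pr:basic}]
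(i) By \eqref{eq:const} and \eqref{eq:trace}, the form $e\mapsto Q_u(e^\top)$ is negative definite on a subspace of $\R^{N+1}$ of codimension at most $n+1$.

(ii) Let $\varphi$ be a Lipschitz function and $(e_k)$ an orthonormal basis of $\R^{N+1}$. We apply Lemma~\ref{la:formula} to $\varphi e_k$ and sum over $k$. The mixed terms vanish because $u\cdot\nabla u=0$, and we get
\[
\begin{split}
 \sum_kQ_u\big((\varphi e_k)^\top\big)
 &=(N+1)q(\varphi)+\int(n+1)h^n\varphi^2-h^{n-2}|\nabla\varphi|^2+(n-2)h^{n-4}|du(\nabla\varphi)|^2\\
 &\le(N+n-2)\int h^{n-2}|\nabla\varphi|^2-(N-n)\int h^n\varphi^2 .
\end{split}
\]
We now use a theorem of Grigor'yan, Netrusov and Yau \cite[Theorem 1.1]{GNY}. For a finite nonatomic measure $\mu$ on $\Sp^n$ and $k\ge1$, it provides $k$ annuli $A_i=\{r_i\le d(\cdot,x_i)<R_i\}$ with $\mu(A_i)\ge c(n)\mu(\Sp^n)/k$, such that the annuli $2A_i=\{r_i/2\le d(\cdot,x_i)<2R_i\}$ are pairwise disjoint.

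Take $\mu=h^n\,d\!\vol$ and $k=n+3$. The usual radial cutoff functions $\varphi_i$ equal $1$ on $A_i$, vanish outside $2A_i$, and satisfy $\int|\nabla\varphi_i|^n\le C(n)$. By H\"older's inequality and $N=n+1$,
\[
 \sum_kQ_u\big((\varphi_ie_k)^\top\big)\le C'(n)E(u)^{1-2/n}-c'(n)E(u).
\]
If $E(u)$ exceeds a dimensional constant, the right-hand side is negative. Each $2A_i$ then carries a field on which $Q_u$ is negative, and $\ind(u)\ge n+3$.
\end{proof}

For the rest of this section let $M=\Sp^n$ and $E(u)>E_0$. The coordinate functions $x_1,\dots,x_{n+1}$ of $\Sp^n$ satisfy $\sum x_i^2=1$ and $\sum|\nabla x_i|^2=n$. The margin mentioned in the introduction is
\begin{equation}\label{eq:margin}
 D:=-\sum_{i=1}^{n+1}q(x_i)=\int_{\Sp^n}h^n-nh^{n-2}\ \ge\ E(u)-E_0^{2/n}E(u)^{1-2/n}>0 ,
\end{equation}
where we used H\"older's inequality. The next lemma shows that $u$ is close to a subspace of small dimension when $D$ is small. It is a stability statement for the inequality of Hersch and El Soufi--Ilias \cite{H,EI}; for stability results on surfaces see \cite{KNPS}.

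\begin{lemma}\label{la:stable}
There is a subspace $W\subset\R^{N+1}$ of codimension at most $n+2$ such that the orthogonal projection $u_W$ of $u$ onto $W$ satisfies
\begin{equation}\label{eq:stable}
 \int_{\Sp^n}h^n|u_W|^2\le9nD,\qquad(n-2)\int_{\Sp^n}h^{n-4}|\nabla u_W|^2\le25nD .
\end{equation}
\end{lemma}
\begin{proof}
Let $\|\cdot\|$ be the $L^2$-norm for the uniform probability measure on $\Sp^n$. Put
\[
 \lambda:=\frac h{\sqrt n},\qquad m:=\fint\lambda^n=\frac{E(u)}{E_0}>1,\qquad d:=\fint(\lambda^n-\lambda^{n-2})=\frac D{E_0}.
\]
As $n\ge3$, the inequality between the arithmetic and geometric means gives $(n-3)\lambda^n+2\lambda^{n/2}+1\ge n\lambda^{n-2}$. Equivalently,
\[
 (\lambda^{n/2}-1)^2+2(\lambda^n-1)\le n(\lambda^n-\lambda^{n-2}).
\]
We average and use $m>1$ to obtain
\begin{equation}\label{eq:hell}
 \|\lambda^{n/2}-1\|^2\le nd .
\end{equation}

Next we estimate the mean value $\bar u:=\fint u$. The function $f:=\lambda^{n/2}/\sqrt m$ has $\|f\|=1$, and
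\[
 \|\lambda^{n/2}-1\|^2=(\sqrt m-1)^2+\sqrt m\,\|1-f\|^2\ge\|1-f\|^2 .
\]
By \eqref{eq:ue} we have $\bar u=\fint(1-f^2)u$. Hence
\begin{equation}\label{eq:mean}
 |\bar u|^2\le\|1+f\|^2\,\|1-f\|^2\le4nd .
\end{equation}

Write $u=\bar u+\sum_{i=1}^{n+1}x_ib_i+u'$, where $b_i\in\R^{N+1}$ and $u'$ contains only spherical harmonics of degree at least two. Let $W$ be the orthogonal complement of $\bar u,b_1,\dots,b_{n+1}$. Then $|u_W|\le|u'|$. The first two nonzero eigenvalues of $\Sp^n$ are $n$ and $2n+2$, and $\|u\|=1$. Thus
\[
 n\fint\lambda^2=\|\nabla u\|^2\ge n(1-|\bar u|^2)+(n+2)\|u'\|^2 .
\]
Since $\lambda^2-1\le\lambda^{n-2}(\lambda^2-1)$, we have $\fint(\lambda^2-1)\le d$. With \eqref{eq:mean} this yields
\[
 \|u_W\|^2\le\frac n{n+2}(1+4n)d\le4nd .
\]
By $|u_W|\le1$ and \eqref{eq:hell},
\[
 \|\lambda^{n/2}u_W\|\le\|u_W\|+\|\lambda^{n/2}-1\|\le3\sqrt{nd}.
\]
Squaring and multiplying by $E_0$ gives the first estimate in \eqref{eq:stable}.

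For the second one we split the domain. On $\{\lambda^2\ge1/2\}$ we have $(n-2)h^{n-4}\le2h^{n-2}$. By \eqref{eq:ue}, this set contributes at most
\[
 2\int h^{n-2}|\nabla u_W|^2=2\int h^n|u_W|^2\le18nD .
\]
On $\{\lambda^2<1/2\}$ we have $\lambda^{n/2}\le2^{-3/4}<3/5$, and so
\[
 (n-2)h^{n-4}|\nabla u_W|^2\le nh^{n-2}\le n^{n/2}\le7n^{n/2}(\lambda^{n/2}-1)^2 .
\]
By \eqref{eq:hell}, this set contributes at most $7nD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:index}]
Hersch's lemma \cite{H,LY} says that a nonzero finite nonatomic measure on $\Sp^n$ can be pushed forward by a conformal diffeomorphism to a measure with center of mass at the origin. Energy and index are conformally invariant, so we may assume that
\begin{equation}\label{eq:balance}
 \int_{\Sp^n}h^nx_i=0,\qquad i=1,\dots,n+1 .
\end{equation}
Let $D$ and $W$ be given by \eqref{eq:margin} and Lemma~\ref{la:stable} for this normalized map.

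We have $\sum_ix_i\nabla x_i=0$, and $\sum_i\langle Z,\nabla x_i\rangle^2=|Z|^2$ for tangent vectors $Z$. Together with \eqref{eq:ue} this gives, for $e\in\R^{N+1}$,
\[
 \sum_iR(x_ie)=(n+2)\int h^nu_e^2+(n-2)\int h^{n-4}|\nabla u_e|^2 .
\]
Let $T_i\ge0$ be the trace of the form $e\mapsto R(x_ie)$ on $W$. By Lemma~\ref{la:stable},
\[
 \sum_iT_i\le KD,\qquad K:=9n(n+2)+25n=9n^2+43n .
\]
The set $I:=\{i:q(x_i)<0\}$ is not empty, and $D\le\sum_{i\in I}|q(x_i)|$. Hence we can fix an index $i$ with
\[
 q(x_i)<0\qquad\text{and}\qquad T_i\le K|q(x_i)| .
\]

Consider $v=e'+x_ie$ with $e'\in\R^{N+1}$ and $e\in W$. By \eqref{eq:balance} we have $q(e',x_ie)=0$. Since $R$ is nonnegative, $R(v)\le10R(e')+\frac{10}9R(x_ie)$. Lemma~\ref{la:formula} now gives
\[
 Q_u(v^\top)\le\Big(10R(e')-E(u)|e'|^2\Big)+\Big(\tfrac{10}9R(x_ie)-|q(x_i)|\,|e|^2\Big).
\]
By \eqref{eq:const} and \eqref{eq:trace}, the first bracket is negative definite on a subspace $V_0\subset\R^{N+1}$ of codimension at most $10(n+2)$. The second is negative definite on a subspace $V_1\subset W$ of codimension at most $\frac{10}9K$ in $W$. So $Q_u(v^\top)<0$ for every nonzero $(e',e)\in V_0\times V_1$. In particular $(e',e)\mapsto v^\top$ is injective on this space. We conclude that
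\[
\begin{split}
 \ind(u)&\ge2(N+1)-11(n+2)-\tfrac{10}9K\\
 &\ge2N+2-(10n^2+59n+22)\ge2N+2-10(n+3)^2 .\qedhere
\end{split}
\]
\end{proof}

\section{Critical points of the approximate energies}\label{s:minmax}
Let $p_j:=n+1/j$ and $\delta_j:=1/j$. We use the weights and functionals
\[
 a_j(s):=(\delta_j+s)^{\frac{n-2}2}\big(1+(\delta_j+s)^{\frac n2}\big)^{\frac{p_j-n}n},\qquad
 E_j(u):=\frac n2\int_M\int_0^{|\nabla u|^2}a_j(s)\,ds .
\]
In the notation of \cite{DML}, $E_j=nE_{p_j,\delta_j}$. Clearly $E\le E_j$. The integrands converge locally uniformly and have $p_j$-growth with uniform constants. Hence $E_j\to E$ uniformly on bounded subsets of $W^{1,p}$, for every $p>n$.

We recall the standard properties of $E_j$. It is of class $C^2$ on the Banach manifold $W^{1,p_j}(M,\Sp^N)$. It satisfies the Palais--Smale condition. Indeed, a subsequence of a Palais--Smale sequence $(v_k)$ converges weakly and uniformly to some $v$. Testing with the tangential part of $v_k-v$, and using
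\[
 \big\langle a_j(|\xi|^2)\xi-a_j(|\zeta|^2)\zeta,\xi-\zeta\big\rangle\ge c|\xi-\zeta|^{p_j},
\]
gives strong convergence. Critical points of $E_j$ are H\"older continuous because $p_j>n$. They are therefore $C^{1,\alpha}$, and they are smooth because $\delta_j>0$; see \cite{U}, \cite[Section 3]{HL} and \cite{DML}.

At a critical point $u$, the second variation along $(u+tw)/|u+tw|$, with $w\cdot u=0$, is $n$ times
\[
 Q_{j,u}(w):=\int_Ma_j(|\nabla u|^2)\big(|\nabla w|^2-|\nabla u|^2|w|^2\big)+2a_j'(|\nabla u|^2)\langle\nabla u,\nabla w\rangle^2 .
\]
We write $\ind_j(u)$ for the index of this form on Lipschitz fields.

The min-max construction starts from a map whose energy does not accumulate in small balls of the target.
\begin{definition}
A Lipschitz map $\phi\colon M\to\Sp^N$ has \emph{density at most $\Theta$} if $\operatorname{ess\,inf}|\nabla\phi|>0$ and there is $s_0>0$ such that
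\begin{equation}\label{eq:density}
 \int_{\phi^{-1}(B(z,s))}|\nabla\phi|^n\le\Theta\,n^{n/2}|B^n|s^n\qquad\text{for all }z\in\Sp^N,\ 0<s\le s_0 .
\end{equation}
\end{definition}
The balls are those of $\R^{N+1}$. The condition depends only on $[g]$.

\begin{proposition}\label{pr:minmax}
Suppose that $\vol(M,g)=1$, that $\phi\colon M\to\Sp^N$ has density at most $\Theta$, and that $\lambda_1(g)^{n/2}>\Theta E_0$. Then for all large $j$ there is a smooth critical point $u_j$ of $E_j$ with $\ind_j(u_j)\le N+1$, such that
\[
 E_j(u_j)\to c\qquad\text{for some }c\in[\lambda_1(g)^{n/2},\infty).
\]
\end{proposition}

For $b\in\R^{N+1}$ with $|b|<1$ consider the conformal diffeomorphism of $\Sp^N$
\[
 G_b(y):=b+(1-|b|^2)\frac{y+b}{|y+b|^2},\qquad\text{with conformal factor}\quad k_b(y):=\frac{1-|b|^2}{|y+b|^2}.
\]
\begin{lemma}\label{la:boundary}
If $\phi$ has density at most $\Theta$, then
\[
 \limsup_{|b|\to1}E(G_b\circ\phi)\le\Theta E_0,\qquad\lim_{|b|\to1}\int_M|G_b\circ\phi-b|=0 .
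\]
\end{lemma}
\begin{proof}
Let $r=|b|$ and $z=-b/r$. For $y\in\Sp^N$ we have $|y+b|^2=(1-r)^2+r|y-z|^2$. So $k_b$ is a decreasing function of $|y-z|$, and it is $O(1-r)$ outside $B(z,s_0)$. The layer cake formula and \eqref{eq:density} give
\[
\begin{split}
 E(G_b\circ\phi)=\int_Mk_b(\phi)^n|\nabla\phi|^n
 &\le\Theta n^{n/2}\int_{\R^n}\Big(\frac{1-r^2}{(1-r)^2+r|x|^2}\Big)^ndx+o(1)\\
 &=\Theta E_0\Big(\frac{1+r}{2\sqrt r}\Big)^n+o(1).
\end{split}
\]
Moreover $|G_b-b|^2=(1-r^2)k_b$. Therefore
\[
 \int_M|G_b\circ\phi-b|^{2n}|\nabla\phi|^n=(1-r^2)^nE(G_b\circ\phi)\to0 .
\]
As $|\nabla\phi|$ is bounded from below, the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:minmax}]
Let $\gamma_0(b):=G_b\circ\phi$. By Lemma~\ref{la:boundary} there is $r\in(0,1)$ such that, on the boundary of $P:=\overline{B(0,r)}\subset\R^{N+1}$,
\begin{equation}\label{eq:bdry}
 \max_{\partial P}E\circ\gamma_0<\lambda_1(g)^{n/2},\qquad\Big|\int_M\gamma_0(b)-b\Big|<r\quad\text{for }b\in\partial P .
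\end{equation}
Let $\Gamma_j$ be the set of continuous maps $\gamma\colon P\to W^{1,p_j}(M,\Sp^N)$ that agree with $\gamma_0$ on $\partial P$. These sets increase with $j$ and contain $\gamma_0|_P$. Define
\[
 c_j:=\inf_{\gamma\in\Gamma_j}\max_PE_j\circ\gamma,\qquad c:=\inf_{\gamma\in\bigcup_j\Gamma_j}\max_PE\circ\gamma<\infty .
\]
From $E\le E_j$ we get $c\le c_j$. For each fixed $\gamma$ we have $E_j\circ\gamma\to E\circ\gamma$ uniformly, so $\limsup c_j\le c$. Thus $c_j\to c$.

Let $\gamma\in\Gamma_j$. By \eqref{eq:bdry} and degree theory, the continuous map $b\mapsto\int_M\gamma(b)$ has a zero in $P$. The corresponding map $v=\gamma(b)$ satisfies
\[
 \lambda_1(g)=\lambda_1(g)\int_M|v|^2\le\int_M|\nabla v|^2\le E(v)^{2/n}.
\]
Hence $c\ge\lambda_1(g)^{n/2}$. By \eqref{eq:bdry}, it follows that $\max_{\partial P}E_j\circ\gamma_0<c_j$ for large $j$. Lemma~\ref{la:morse} now provides a critical point $u_j$ with $E_j(u_j)=c_j$ and $\ind_j(u_j)\le N+1$.
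\end{proof}

\section{The index of a bubble tree}\label{s:bubble}
To pass to the limit we use the following theorem from the preprint of Di Matteo and Lamm \cite[Theorem 1.4]{DML}. They prove it for all homogeneous targets, by means of the conservation laws given by the isometries. We state it for spheres, in our normalization.

\begin{theorem}[Di Matteo--Lamm]\label{th:dml}
Let $u_j\colon M\to\Sp^N$ be smooth critical points of $E_j$ with $\sup_jE(u_j)<\infty$. After passing to a subsequence, there are an $n$-harmonic map $\omega_0\colon M\to\Sp^N$ and nonconstant $n$-harmonic maps $\omega_1,\dots,\omega_\ell\colon\Sp^n\to\Sp^N$, $\ell\ge0$, all of class $C^{1,\alpha}$, such that
\[
 \lim_jE_j(u_j)=\lim_jE(u_j)=\sum_{i=0}^\ell E(\omega_i),
\]
and $u_j$ converges to the bubble tree formed by these maps, locally in $C^1$ away from the attachment points.
\end{theorem}
The last assertion has the usual meaning. There is a finite set $F_0\subset M$ such that $u_j\to\omega_0$ in $C^1_{\rm loc}(M\setminus F_0)$. For $i\ge1$ there are points $y_{ij}\in M$, scales $\rho_{ij}\to0$ and finite sets $F_i\subset\R^n$ such that
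\[
 u_j\big(\exp_{y_{ij}}(\rho_{ij}\,\cdot)\big)\to\omega_i\qquad\text{in }C^1_{\rm loc}(\R^n\setminus F_i),
\]
where $\omega_i$ is written in stereographic coordinates. If $K_0\subset M\setminus F_0$ and $K_i\subset\R^n\setminus F_i$ are compact, then $K_0$ and the sets $\exp_{y_{ij}}(\rho_{ij}K_i)$ are pairwise disjoint for large $j$.

As for harmonic maps from surfaces, the index is lower semicontinuous under this convergence.
\begin{proposition}\label{pr:lsc}
Along the subsequence of Theorem~\ref{th:dml},
\[
 \sum_{i=0}^\ell\ind(\omega_i)\le\liminf_j\ind_j(u_j).
\]
\end{proposition}
\begin{proof}
For each $i$ let $Y_i$ be a finite-dimensional space of Lipschitz fields on which $Q_{\omega_i}$ is negative definite. This form is continuous on $W^{1,2}$, because $\nabla\omega_i$ is bounded. Points have zero capacity. After multiplication by a cutoff function we may therefore assume that all fields in $Y_i$ are supported in a compact set $K_i$ as above. Here we use the conformal invariance of $Q_{\omega_i}$ to pass from $\Sp^n$ to $\R^n$.

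Fix $i$. Put $\rho=\rho_{ij}$ if $i\ge1$, and $\rho=1$ if $i=0$. Let $\tilde u_j$ be the rescaled map on $K_i$ and $g_j$ the pullback of $\rho^{-2}g$. For $i\ge1$ the metrics $g_j$ converge to the Euclidean one. For $w\in Y_i$ the fields $w_j:=w-(w\cdot\tilde u_j)\tilde u_j$ converge to $w$ in $W^{1,\infty}$. Regarded as fields along $u_j$, they satisfy
\begin{equation}\label{eq:rescaled}
 \rho^{p_j-n}Q_{j,u_j}(w_j)=\int_{K_i}\tilde a_j(s)\big(|\nabla w_j|^2-s|w_j|^2\big)+2\tilde a_j'(s)\langle\nabla\tilde u_j,\nabla w_j\rangle^2 .
\end{equation}
The right-hand side is computed in the metric $g_j$, with $s=|\nabla\tilde u_j|^2$ and
\[
 \tilde a_j(s):=t^{\frac{n-2}2}\big(\rho^n+t^{\frac n2}\big)^{\frac{p_j-n}n},\qquad t:=\rho^2\delta_j+s .
\]
We have
\[
 t^{\frac{p_j-2}2}\le\tilde a_j(s)\le t^{\frac{n-2}2}\big(1+t^{\frac n2}\big)^{\frac{p_j-n}n},\qquad
 \frac{2s\tilde a_j'(s)}{\tilde a_j(s)}=\frac st\Big(n-2+(p_j-n)\frac{t^{n/2}}{\rho^n+t^{n/2}}\Big).
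\]
Since $n>2$, it follows that $\tilde a_j(s)\to s^{(n-2)/2}$ and $2s\tilde a_j'(s)\to(n-2)s^{(n-2)/2}$, uniformly for bounded $s$. So the integrand in \eqref{eq:rescaled} is uniformly bounded and converges almost everywhere to the integrand of $Q_{\omega_i}(w)$. This includes the set $\{\nabla\omega_i=0\}$, where the limit is zero. Hence \eqref{eq:rescaled} converges to $Q_{\omega_i}(w)$.

As $Y_i$ has finite dimension, the form $w\mapsto Q_{j,u_j}(w_j)$ is negative definite on $Y_i$ for large $j$. Fields that belong to different $i$ have disjoint supports. Therefore $\ind_j(u_j)\ge\sum_i\dim Y_i$ for large $j$.
\end{proof}

\section{Existence: Proof of Theorem~\ref{th:main}}\label{s:main}
The min-max level is separated from $E_0$ by the following result of \cite{P1}.
\begin{theorem}[Petrides]\label{th:petrides}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge3$ which is not conformally diffeomorphic to the round sphere. Then $\Lambda_1(M,[g])>n|\Sp^n|^{2/n}=E_0^{2/n}$.
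\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $(M,g)$ is conformally diffeomorphic to $\Sp^n$, we take a conformal diffeomorphism onto a totally geodesic $n$-sphere in $\Sp^N$. Otherwise, by Theorem~\ref{th:petrides} and conformal invariance, we may assume that $\vol(M,g)=1$ and $\lambda_1(g)^{n/2}>\Theta E_0$ for some $\Theta>1$.

By Nash's theorem \cite{N}, $(M,g)$ has a $C^1$ isometric embedding into $\R^{2n+1}\subset\R^N$. Composing with inverse stereographic projection, we get a conformal $C^1$ embedding $\phi\colon M\to\Sp^N$. The left-hand side of \eqref{eq:density} then equals $n^{n/2}\mathcal H^n(\phi(M)\cap B(z,s))$. For small $s$ the set $\phi(M)\cap B(z,s)$ lies in a graph over an $n$-plane, whose Lipschitz constant tends to zero with $s$, uniformly in $z$. Hence $\phi$ has density at most $\Theta$.

Let $u_j$ and $c$ be given by Proposition~\ref{pr:minmax}. By Theorem~\ref{th:dml} and Proposition~\ref{pr:lsc},
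\[
 \sum_{i=0}^\ell E(\omega_i)=c>E_0,\qquad\sum_{i=0}^\ell\ind(\omega_i)\le N+1 .
\]
If two of the maps $\omega_i$ were nonconstant, Proposition~\ref{pr:basic}(i) would give $2(N-n)\le N+1$. This is impossible, as $N\ge2n+2$. So exactly one of them is nonconstant, and its energy is $c$.

Suppose that it is defined on $\Sp^n$, that is, $\ell=1$. Since $c>E_0$, Theorem~\ref{th:index} gives
\[
 \ind(\omega_1)\ge2N+2-10(n+3)^2\ge N+2,
\]
a contradiction. Hence $\ell=0$. The map $u:=\omega_0$ is $n$-harmonic on $M$, attains the min-max level $c>E_0$, and has index at most $N+1$.
\end{proof}

\section{Codimension one: Proof of Theorem~\ref{th:low}}\label{s:low}
For $N=n+1$ we do not exclude bubbles. We show that they cannot carry all of the energy. Since $M$ need not embed in $\Sp^{n+1}$, we first need a different initial map.

\begin{lemma}\label{la:pl}
There is a constant $\Theta(n)$ such that every closed Riemannian $n$-manifold admits a map $\phi\colon M\to\Sp^{n+1}$ of density at most $\Theta(n)$.
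\end{lemma}
\begin{proof}
After scaling, $M$ has sectional curvatures in $[-1,1]$ and injectivity radius at least $1$. Such a manifold has a triangulation of bounded geometry, see \cite{BDG,Bo}. This means that, for some integer $L=L(n)$, each vertex belongs to at most $L$ simplices of dimension $n$, and each of these simplices is, after a rescaling, $L$-bi-Lipschitz parametrized by the standard simplex. Below, ``simplex'' means closed $n$-simplex.

Color the vertices with $nL+1$ colors so that adjacent vertices have different colors. Assign a point of $\R^{n+1}$ to each color, in such a way that any $n+1$ of these points are affinely independent. Send each vertex to a point within distance $\eps$ of the point of its color, and extend affinely over the simplices. Call the resulting map $\psi\colon M\to\R^{n+1}$, and let $\phi$ be its composition with inverse stereographic projection. If $\eps=\eps(n)$ is small, then $\phi$ is $C(n)$-bi-Lipschitz on each rescaled simplex $\sigma$. Thus $\operatorname{ess\,inf}|\nabla\phi|>0$, and by scale invariance
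\begin{equation}\label{eq:simplex}
 \int_{\sigma\cap\phi^{-1}(B(z,s))}|\nabla\phi|^n\le C'(n)s^n\qquad\text{for all }z\text{ and }s .
\end{equation}

Pairwise disjoint simplices have no common vertices, so their images can be moved independently. For a generic choice of the images of the vertices, the hyperplanes spanned by the $\psi$-images of any $n+2$ pairwise disjoint simplices therefore have no common point. A simplex meets at most $(n+1)L$ simplices, itself included. So any collection of more than $(n+1)^2L$ simplices contains $n+2$ pairwise disjoint ones. It follows that each point of $\Sp^{n+1}$ lies in at most $(n+1)^2L$ of the compact sets $\phi(\sigma)$. By compactness there is $s_0>0$ such that each ball $B(z,s_0)$ meets at most this many of them. Summing \eqref{eq:simplex} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:low}]
With $C_1$ from Proposition~\ref{pr:basic}(ii), define $\Lambda(n)$ by
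\[
 \Lambda(n)^{n/2}:=\max\{\Theta(n)E_0,\ (n+2)C_1\}.
\]
After a conformal change we have $\vol(M,g)=1$ and $\lambda_1(g)>\Lambda(n)$. By Lemma~\ref{la:pl} we can apply Proposition~\ref{pr:minmax} with $N=n+1$. Theorem~\ref{th:dml} and Proposition~\ref{pr:lsc} then give
\[
 \sum_{i=0}^\ell E(\omega_i)>(n+2)C_1,\qquad\sum_{i=0}^\ell\ind(\omega_i)\le n+2 .
\]
By Proposition~\ref{pr:basic}(i) every bubble has index at least one, so $\ell\le n+2$. By Proposition~\ref{pr:basic}(ii) every bubble has energy at most $C_1$. Hence $E(\omega_0)>0$, and $u:=\omega_0$ is the required map.
\end{proof}

\appendix
\section{On the index of min-max critical points}
Upper bounds for the index by the number of parameters are well known in Hilbert spaces, see \cite{LS,FG}. We work in $W^{1,p}$ with $p>2$, so we include a proof. It follows the idea of Fang and Ghoussoub \cite{FG} of pushing a family in directions of concavity.

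\begin{lemma}\label{la:morse}
Let $P$, $\gamma_0$, $\Gamma_j$ and $c_j$ be as in the proof of Proposition~\ref{pr:minmax}, and assume that $\max_{\partial P}E_j\circ\gamma_0<c_j$. Then $E_j$ has a critical point $u$ with $E_j(u)=c_j$ and $\ind_j(u)\le N+1$.
\end{lemma}
\begin{proof}
Fix $j$. Let $\mathcal X:=W^{1,p_j}(M,\Sp^N)$ and let $\|\cdot\|$ be the $W^{1,p_j}$-norm. By the Palais--Smale condition, the set $\mathcal K$ of critical points at level $c_j$ is compact.

We use the min-max principle in the form of \cite[Theorem 3.2]{G}: if $\gamma_k\in\Gamma_j$ and $\max_PE_j\circ\gamma_k\to c_j$, then there is a Palais--Smale sequence at level $c_j$ whose distance from $\gamma_k(P)$ tends to zero. Consequently, along a subsequence,
\begin{equation}\label{eq:near}
 \gamma_k(b_k)\to u\qquad\text{for some }b_k\in P\text{ and }u\in\mathcal K .
\end{equation}

Suppose that every $u\in\mathcal K$ has index at least $N+2$. The map $\pi(v):=v/|v|$ is smooth on a neighborhood of $\mathcal X$ in $W^{1,p_j}(M,\R^{N+1})$, and $\mathcal E:=E_j\circ\pi$ is $C^2$ there. By continuity and compactness we find $v_1,\dots,v_m\in\mathcal K$, radii $r_i>0$, Euclidean spaces $Y_i$ of Lipschitz fields with $\dim Y_i=N+2$, and constants $\kappa,L>0$ with the following properties. The balls $B(v_i,r_i)$ cover $\mathcal K$. The balls $B(v_i,4r_i)$ do not meet $\gamma_0(\partial P)$. Finally,
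\begin{equation}\label{eq:concave}
 D^2\mathcal E(v+s\xi)[\xi,\xi]\le-2\kappa,\qquad\|\pi(v+s\xi)-v\|\le Ls
\end{equation}
for all $v\in\mathcal X\cap B(v_i,4r_i)$, all unit vectors $\xi\in Y_i$ and all $s\in[0,r_i]$. Fix $\tau>0$ such that $\tau$ and $mL\tau$ are at most $\min_ir_i$.

Let $\gamma\in\Gamma_j$, $\eps>0$ and $i\in\{1,\dots,m\}$. Let $Z(b)\in Y_i$ represent the restriction of $D\mathcal E(\gamma(b))$ to $Y_i$. Since $\dim Y_i>\dim P$, smooth approximation and Sard's theorem give a continuous map $\tilde Z\colon P\to Y_i\setminus\{0\}$ with $|Z-\tilde Z|\le\eps$. The unit field $\xi:=-\tilde Z/|\tilde Z|$ satisfies $D\mathcal E(\gamma(b))[\xi(b)]\le\eps$. Take a continuous function $\chi\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,3]$ and $0$ on $[4,\infty)$, and set
\[
 s(b):=\tau\,\chi\big(\|\gamma(b)-v_i\|/r_i\big),\qquad\gamma'(b):=\pi\big(\gamma(b)+s(b)\xi(b)\big).
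\]
Then $\gamma'\in\Gamma_j$. By \eqref{eq:concave} and Taylor's formula,
\[
 \|\gamma'(b)-\gamma(b)\|\le L\tau,\qquad E_j(\gamma'(b))\le E_j(\gamma(b))+\eps\tau-\kappa s(b)^2 .
\]

Perform this step for $i=1,\dots,m$ in turn, and call the result $\gamma^*$. Then $\max_PE_j\circ\gamma^*\le\max_PE_j\circ\gamma+m\eps\tau$. If $\gamma^*(b)\in B(v_i,2r_i)$, then the corresponding point was in $B(v_i,3r_i)$ before step $i$, so that $s(b)=\tau$ in that step. In this case
\begin{equation}\label{eq:drop}
 E_j(\gamma^*(b))\le\max_PE_j\circ\gamma+m\eps\tau-\kappa\tau^2 .
\end{equation}

Apply the construction to a minimizing sequence $\gamma_k$, with $\eps_k\to0$. The sequence $\gamma_k^*$ is again minimizing. By \eqref{eq:near} there are points $\gamma_k^*(b_k)$ that converge to an element of $\mathcal K$, so their energies tend to $c_j$. For large $k$ these points lie in one of the balls $B(v_i,2r_i)$, and \eqref{eq:drop} bounds the limit of their energies by $c_j-\kappa\tau^2$. This is a contradiction.
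\end{proof}

\end{document}
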